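\documentclass[12pt,a4paper]{article}
\usepackage{geometry,amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\curl}{curl}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\eps}{\varepsilon}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}
\theoremstyle{definition}
\newtheorem{oss}[teo]{Remark}
\numberwithin{equation}{section}

\title{Nonlinear three-dimensional derivation of the energy of a disclination in a thin sheet}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the minimal energy of a thin sheet with one disclination of either sign in geometrically nonlinear three-dimensional elasticity. No ansatz and no boundary condition is imposed. For thickness $h$ and defect angle $\alpha$ the energy is of order $|\alpha|h^2\log(1+|\alpha|/h^2)$, uniformly in both parameters. This settles a problem posed by Kupferman, Maor and Padilla-Garza. As $|\alpha|/h^2\to\infty$ we identify the exact prefactor through a cell problem for closed curves on the sphere. For isotropic sheets this justifies the formulas of Seung and Nelson, and shows that the optimal cone for $-\pi/3\le\alpha<0$ is a two-fold saddle.
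\end{abstract}

\noindent{\bf AMS subject classification:} 49J45, 74K20, 74B20, 74G65.

\section{Introduction}

A disclination is the defect created by removing a wedge from a sheet, or by inserting one, and glueing the edges. Pentagons and heptagons in a hexagonal membrane are the basic examples. We denote the removed angle by $\alpha$, so that $\alpha<0$ corresponds to an inserted wedge. A flat sheet of unit radius then stores an energy of order $\alpha^2$ per unit thickness. If the thickness $h$ is small, the sheet can release most of this energy by buckling.

The buckled state is usually computed by assuming that the sheet is an unstretched cone outside a core of radius $\rho$. In this way Seung and Nelson \cite{SN} found, for small angles, the energies
\begin{equation}\label{SN}
\alpha\,Bh^2\log\frac1\rho\quad\text{if }\alpha>0,\qquad\qquad 3|\alpha|\,Bh^2\log\frac1\rho\quad\text{if }\alpha<0,
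\end{equation}
where $Bh^2$ is the bending modulus per unit thickness. The first corresponds to a circular cone and the second to a saddle. Cones with a finite excess angle, known as e-cones, were described by M\"uller, Ben Amar and Guven \cite{MBG}.

Lower bounds without an ansatz were first obtained for positive disclinations. Olbermann \cite{O17} found the leading order of the energy in two plate models, and the order $h^2|\log h|$ in three-dimensional elasticity, with a constant depending on $\alpha$. For a plate model he then bounded the remainder and proved convergence to the circular cone \cite{O18}. Recently Kupferman, Maor and Padilla-Garza \cite[Theorem 1.1]{KMP} treated both signs in three dimensions. For $|\alpha|<\pi$ they showed that the minimal energy satisfies
\begin{equation}\label{KMP}
\frac1C\,\alpha^2h^2|\log h|\le E(\alpha,h)\le C\min\big\{\alpha^2,\ |\alpha|h^2|\log h|\big\},
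\end{equation}
and they conjectured that the upper bound is tight. Logarithmic laws are also known for sheets without defects on which a cone is imposed through boundary values \cite{BKN,MO,CD}.

In this paper we close the gap in \eqref{KMP} by proving that
\begin{equation}\label{introlaw}
E(\alpha,h)\simeq|\alpha|h^2\log\Big(1+\frac{|\alpha|}{h^2}\Big).
\end{equation}
Thus the conjecture holds when $|\alpha|\ge h^{p}$ for a fixed $p<2$, and when $|\alpha|\le Ch^2$. Between these ranges the logarithm has to be corrected as in \eqref{introlaw}. We also compute the constant: as $|\alpha|/h^2\to\infty$,
\begin{equation}\label{introsharp}
E(\alpha,h)=(1+o(1))\,h^2\log\frac{\sqrt{|\alpha|}}{h}\ \min_\gamma\frac1{24}\int_0^{2\pi-\alpha}q\,\kappa^2\,d\theta .
\end{equation}
Here $\gamma$ ranges over the closed curves of length $2\pi-\alpha$ on the unit sphere, $\kappa$ is the geodesic curvature, and $q$ is determined by the elastic moduli. In the isotropic case \eqref{introsharp} reduces to \eqref{SN} as $\alpha\to0$. To our knowledge the constant was not known in three-dimensional elasticity for either sign, nor for $\alpha<0$ in any plate model that allows stretching.

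The method comes from the derivation of the line tension of dislocations by Garroni, Marziani and Scala \cite{GMS}, which builds on the work of Scardia and Zeppieri \cite{SZ}. There a logarithmic energy is split over dyadic scales and is linearised on each scale by compactness. The compactness is supplied by an auxiliary cell problem containing a penalisation, which is paid for by an arbitrarily small fraction of the total energy.

We use a penalisation in the same way, but it has a further task. On a single annulus, the plate theories of Friesecke, James and M\"uller \cite{FJM02,FJM06} only show that the limit is developable. They give no reason for it to be a cone. Our penalisation is a weighted sum of the energies on all the scales. It makes the limit defined on the whole punctured cone, and it is infinite if the limit bends along a ruling that misses the apex. The conical ansatz thus becomes a conclusion (Subsection \ref{sec:aux}).

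As in \cite{O17,KMP}, we do not exclude self-penetration. We obtain no rate for the error in \eqref{introsharp}, and we do not treat the problem for edge dislocations which is also raised in \cite{KMP}.

\section{The model and the results}

Fix $\bar\alpha\in(0,2\pi)$. Throughout the paper
\[
0<|\alpha|\le\bar\alpha,\qquad \Theta:=2\pi-\alpha,\qquad\delta:=\sqrt{|\alpha|},
\]
and $\Theta_j,\delta_j$ have the same meaning for an angle $\alpha_j$.

Let $\Sigma:=(0,\infty)\times\R$, with coordinates $(r,\theta)$ and metric $dr^2+r^2d\theta^2$. Put $e_r:=(\cos\theta,\sin\theta,0)$ and $e_\theta:=(-\sin\theta,\cos\theta,0)$. The map $x=(r\cos\theta,r\sin\theta)$ is a local isometry. Hence the Cartesian gradient $\nabla'=(\partial_1,\partial_2)$ and the area element $dx=r\,dr\,d\theta$ are defined on all of $\Sigma$. The midsurface of the sheet is the quotient of $\{r<1\}$ by $\theta\mapsto\theta+\Theta$.

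A \emph{deformation of thickness $h$ on $(a,b)$} is a map
\[
y\colon(a,b)\times\R\times(-h/2,h/2)\to\R^3
\]
which is $\Theta$-periodic in $\theta$ and of class $W^{1,2}$ on bounded ranges of $\theta$. Its gradient is
\[
\nabla y=(\nabla'y\,|\,\partial_zy)=\partial_ry\otimes e_r+\tfrac1r\partial_\theta y\otimes e_\theta+\partial_zy\otimes e_3 .
\]
For a weight $\varphi\ge0$ we set
\[
\E_{\alpha,h}(y;\varphi):=\frac1h\int_{-h/2}^{h/2}\int_0^\Theta\int_a^b\varphi(r)\,W(\nabla y)\,r\,dr\,d\theta\,dz,\qquad \E_{\alpha,h}(y):=\E_{\alpha,h}(y;1).
\]
The quantity to be computed is
\[
E(\alpha,h):=\inf\big\{\E_{\alpha,h}(y):\ y\text{ is a deformation of thickness $h$ on }(0,1)\big\}.
\]
On the density $W\colon\R^{3\times3}\to[0,\infty)$ we assume:
\begin{enumerate}[(i)]
\item $W$ is continuous, and $C^2$ near $SO(3)$;
\item $W(QF)=W(F)$ for all $Q\in SO(3)$ and $F\in\R^{3\times3}$;
\item $C_1\dist^2(F,SO(3))\le W(F)\le C_2\dist^2(F,SO(3))$ with $C_1,C_2>0$.
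\end{enumerate}
For $W=\dist^2(\cdot,SO(3))$ this is the model of \cite{KMP}, up to the normalising factor $2/\Theta$.

Let $Q_3(F):=D^2W(I)[F,F]$. This form depends only on $\sym F$ and is positive definite on symmetric matrices. Denoting by $F''$ the upper left $2\times2$ block of $F$, we define
\[
Q_2(A):=\min\{Q_3(F):F''=A\},\qquad q(\theta):=Q_2\big((e_\theta\otimes e_\theta)''\big).
\]
The function $q$ is smooth, periodic and positive. There is a smooth $\xi\colon\R\to\R^3$ such that
\begin{equation}\label{xi}
q(\theta)=Q_3\big(e_\theta\otimes e_\theta+\xi(\theta)\otimes e_3\big).
\end{equation}

Unstretched cones are the maps $r\gamma(\theta)$ with $\gamma$ in
\[
\K_\alpha:=\big\{\gamma\in W^{2,2}_{loc}(\R;\R^3):\ \gamma\text{ is $\Theta$-periodic},\ |\gamma|=|\gamma'|=1\big\}.
\]
We write $n:=\gamma\times\gamma'$ and $\kappa:=\gamma''\cdot n$, so that $\gamma''=-\gamma+\kappa n$ and $n'=-\kappa\gamma'$. The rotation field and the energy of such a cone are
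\[
R_\gamma:=\gamma\otimes e_r+\gamma'\otimes e_\theta+n\otimes e_3,\qquad \F_\alpha(\gamma):=\frac1{24}\int_0^\Theta q\,\kappa^2\,d\theta .
\]
The cell problem and its two linearisations are
\begin{align}
\psi(\alpha)&:=\frac1{|\alpha|}\min_{\K_\alpha}\F_\alpha,\label{cell}\\
\psi(0^\pm)&:=\inf\Big\{\frac1{24}\int_0^{2\pi}q\,(f''+f)^2d\theta:\ \frac12\int_0^{2\pi}(f^2-f'^2)\,d\theta=\pm1\Big\},\label{lincell}
\end{align}
where $f\in W^{2,2}_{loc}(\R)$ is $2\pi$-periodic. So $\psi$ is defined on the compact space $\A:=[-\bar\alpha,0^-]\sqcup[0^+,\bar\alpha]$. The notation $\alpha_j\to\alpha_0\in\A$ always refers to nonzero angles $\alpha_j$.

Our first result says that a sheet with logarithmic energy is conical on almost all dyadic scales. We measure the distance from a cone on the $k$-th annulus by
\[
D_k(y,\gamma):=\frac{4^k}h\int_{-h/2}^{h/2}\int_0^\Theta\int_{2^{-k}}^{2^{1-k}}|\nabla y-R_\gamma|^2\,r\,dr\,d\theta\,dz .
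\]

\begin{teo}[Compactness]\label{thm:comp}
Fix $\alpha$, let $h_j\to0$, and put $N_j:=\lfloor\log_2(\delta/h_j)\rfloor$. Let $y_j$ be deformations of thickness $h_j$ on $(0,1)$ with $\E_{\alpha,h_j}(y_j)\le Ch_j^2|\log h_j|$. Then there are sets $I_j\subset\{1,\dots,N_j\}$ with $\#I_j/N_j\to1$, and curves $\gamma_{j,k}\in\K_\alpha$ for $k\in I_j$, such that
\[
\max_{k\in I_j}D_k(y_j,\gamma_{j,k})\to0,\qquad
\frac{\E_{\alpha,h_j}(y_j)}{h_j^2|\log h_j|}\ge\frac1{N_j}\sum_{k\in I_j}\F_\alpha(\gamma_{j,k})-o(1).
\]
\end{teo}

\begin{teo}[Sharp asymptotics]\label{thm:sharp}
The function $\psi$ is continuous and positive on $\A$, and the following hold.
\begin{enumerate}[(i)]
\item Uniformly for $0<|\alpha|\le\bar\alpha$,
\[
\frac{E(\alpha,h)}{|\alpha|h^2\log(\sqrt{|\alpha|}/h)}-\psi(\alpha)\to0\qquad\text{as }\ \frac{|\alpha|}{h^2}\to\infty .
\]
\item If $\E_{\alpha,h_j}(y_j)/E(\alpha,h_j)\to1$ in Theorem \ref{thm:comp}, then the curves $\gamma_{j,k}$ can be chosen among the minimisers of $\F_\alpha$.
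\end{enumerate}
\end{teo}

\begin{teo}[Scaling law]\label{thm:law}
There is $C=C(W,\bar\alpha)$ such that, for $0<|\alpha|\le\bar\alpha$ and $0<h\le1/2$,
\[
\frac1C\,|\alpha|h^2\log\Big(1+\frac{|\alpha|}{h^2}\Big)\le E(\alpha,h)\le C\,|\alpha|h^2\log\Big(1+\frac{|\alpha|}{h^2}\Big).
\]
\end{teo}

The function $q$ is a trigonometric polynomial of degree at most four. It is therefore constant if $W$ is isotropic or has hexagonal symmetry about $e_3$. In that case the cell problem can be made explicit, in a range which includes the pentagon and the heptagon.

\begin{teo}[Isotropic sheets]\label{thm:iso}
Let $q\equiv12B$ be constant.
\begin{enumerate}[(i)]
\item $\psi(0^+)=B$ and $\psi(0^-)=3B$.
\item If $\alpha>0$, then $\psi(\alpha)=B\frac{4\pi-\alpha}{4\pi-2\alpha}$, and the minimisers of $\F_\alpha$ are the circles of length $\Theta$.
\item If $-\pi/3\le\alpha<0$, then every minimiser of $\F_\alpha$ is a smooth simple curve with exactly four inflection points. After a rotation it satisfies $\gamma(\theta+\Theta/4)=O\gamma(\theta)$, where $O$ is a quarter turn about $e_3$ composed with the reflection $x_3\mapsto-x_3$.
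\end{enumerate}
\end{teo}

\section{Asymptotics on a single scale}

\subsection{One-dimensional Cell Problem}

\begin{oss}\label{rem:pos}
The set $\K_\alpha$ contains a doubly covered circle, so it is not empty. Since $|\gamma''|^2=1+\kappa^2$, every minimising sequence for $\F_\alpha$ has a subsequence converging weakly in $W^{2,2}$, and in $C^1$, to a minimiser. No curve in $\K_\alpha$ has $\kappa\equiv0$, because $\Theta\notin2\pi\mathbb N$. Hence $\psi(\alpha)>0$.

In \eqref{lincell}, let $f_k$ be the $L^2$ norm of the part of $f$ with frequency $k\ge0$. Then
\begin{equation}\label{fourier}
\int_0^{2\pi}(f^2-f'^2)=\sum_k(1-k^2)f_k^2,\qquad\int_0^{2\pi}(f''+f)^2=\sum_k(1-k^2)^2f_k^2 .
\end{equation}
It follows that $\frac1{12}\min q\le\psi(0^\pm)<\infty$.
\end{oss}

For the upper bound we need smooth curves which are almost optimal.

\begin{lem}\label{lem:curves}
Let $\alpha_j\to\alpha_0\in\A$ and $\eps>0$. There are $\Lambda>0$ and, for large $j$, smooth curves $\gamma_j\in\K_{\alpha_j}$ such that
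\[
\|\kappa_j\|_{C^1}\le\Lambda\delta_j,\qquad\limsup_{j\to\infty}\frac{\F_{\alpha_j}(\gamma_j)}{|\alpha_j|}\le\psi(\alpha_0)+\eps .
\]
\end{lem}

\begin{proof}
By the energy of a regular closed curve $\Gamma$ on the sphere we mean $\frac1{24}\int q\kappa^2$, computed in arclength starting from $\Gamma(0)$. Length and energy are continuous for strong convergence in $W^{2,2}$.

\emph{Step 1: $\alpha_0\ne0^\pm$.} Let $\gamma$ minimise $\F_{\alpha_0}$. Choose a smooth $\Theta_0$-periodic field $X$ with $\int\kappa\,n\cdot X\ne0$, and put $\Gamma_s:=(\gamma+sX)/|\gamma+sX|$. The derivative of the length at $s=0$ is $-\int\kappa\,n\cdot X$. So, for small $s_0>0$, the lengths of $\Gamma_{s_0}$ and $\Gamma_{-s_0}$ lie strictly on opposite sides of $\Theta_0$. Moreover all $\Gamma_s$ with $|s|\le s_0$ are regular and have energy less than $|\alpha_0|(\psi(\alpha_0)+\eps)$.

These properties persist if $\gamma$ is replaced, in the formula for $\Gamma_s$, by a sufficiently close mollification. We obtain a compact family of smooth regular curves. For large $j$ it contains a curve of length $\Theta_j$, and we let $\gamma_j$ be its arclength parametrisation.

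\emph{Step 2: $\alpha_0=0^\pm$.} By mollification and multiplication by a constant, there is a smooth competitor $f$ in \eqref{lincell} with value at most $\psi(\alpha_0)+\eps$. The curve $\Gamma_s:=(e_r+sfe_3)/\sqrt{1+s^2f^2}$ has speed and geodesic curvature
\[
|\Gamma_s'|=\frac{(1+s^2f^2+s^2f'^2)^{1/2}}{1+s^2f^2},\qquad
\kappa=s(f''+f)\Big(\frac{1+s^2f^2}{1+s^2f^2+s^2f'^2}\Big)^{3/2}.
\]
Its length is $2\pi\mp s^2+O(s^4)$. This equals $\Theta_j$ for some $s_j$ with $s_j/\delta_j\to1$. The arclength parametrisation of $\Gamma_{s_j}$ has the required properties.
\end{proof}

We now solve the isotropic problem. We use the following inequality of Miura \cite{Mi}: a closed immersed $W^{2,2}$ curve in $\R^3$ of length $\ell$ which has a multiple point satisfies, in arclength,
\begin{equation}\label{miura}
\ell\int_0^\ell|\gamma''|^2\ge4\varpi^*=112.4\ldots
\end{equation}
The constant is the value attained by the figure-eight elastica.

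\begin{proof}[Proof of Theorem \ref{thm:iso}]
For every integer $k\ge0$ we have $(1-k^2)^2\ge1-k^2$ and $(1-k^2)^2\ge3(k^2-1)$. Equality holds in the first for $k=0$ and in the second for $k=2$. With \eqref{fourier} this gives (i).

Fenchel's theorem and the Cauchy--Schwarz inequality give
\[
4\pi^2\le\Big(\int_0^\Theta|\gamma''|\Big)^2\le\Theta\Big(\Theta+\int_0^\Theta\kappa^2\Big),
\]
with equality exactly for circles covered once. These belong to $\K_\alpha$ when $\alpha>0$, and (ii) follows.

For (iii), let $\gamma$ be a minimiser and set
\[
\mu:=\Big(\frac\Theta{2\pi}\Big)^2\in\Big(1,\frac{49}{36}\Big],\qquad m:=\frac1\Theta\int_0^\Theta|\gamma''|^2 .
\]

\emph{Step 1: A competitor.} For $\tau\in(0,\pi/2]$ take a circular arc on the sphere with Euclidean radius $(1+\sin\tau)^{-1/2}$ and central angle $\pi/2+\tau$. Its chord has length $\sqrt2$. Join four equally spaced points of the equator by such arcs, alternately above and below it. This gives a closed $C^1$ curve with $|\gamma''|^2=1+\sin\tau$ and length $2\pi(1+p)(1+\sin\tau)^{-1/2}$, where $p:=2\tau/\pi$. The length varies from $2\pi$ to $2\sqrt2\pi$, so we may choose $\tau$ such that it equals $\Theta$. Then $\nu:=(1+p)^2=\mu(1+\sin\tau)$, and
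\[
(\nu-1)(9-\nu)=p(4-p^2)(4+p)\ge15p>9\tau\ge9\sin\tau .
\]
Hence $\nu(10-\nu)>9\nu/\mu$, that is, $\mu\nu<10\mu-9$. By minimality $m\le1+\sin\tau$, so
\begin{equation}\label{competitor}
m\le2,\qquad\mu^2m<10\mu-9 .
\end{equation}
In particular $\Theta^2m\le2(7\pi/3)^2<108$, and $\gamma$ is simple by \eqref{miura}.

\emph{Step 2: Symmetry.} Since $\kappa\not\equiv0$, the multiplier rule applies. Thus $\gamma$ is a smooth spherical elastica \cite{LS}:
\[
2\kappa''+\kappa^3+(2-c)\kappa=0\qquad\text{for some }c\in\R .
\]
Differentiating shows that the classical first integral $J:=\kappa\gamma+\kappa'\gamma'+\frac12(c-\kappa^2)n$ is a constant vector. Hence $\kappa=J\cdot\gamma$ with $J\neq0$, and after a rotation $J$ is parallel to $e_3$.

If $\kappa$ had no zero, $\gamma$ would lie in an open hemisphere. Its central projection would be a simple closed plane curve with nonvanishing curvature, hence convex. Crofton's formula would give $\Theta\le2\pi$, which is false.

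So $\kappa$ has zeros, and they are simple. The quantity $\kappa'^2+\kappa^4/4+(2-c)\kappa^2/2$ is constant, so $\kappa'$ takes opposite values at consecutive zeros. By uniqueness for the equation there is $k\ge1$ such that $\kappa$ has $2k$ zeros per period and $\kappa(\theta+\Theta/2k)=-\kappa(\theta)$. A spherical curve is determined by its curvature up to a rotation. Therefore
\[
\gamma(\theta+\Theta/2k)=O\gamma(\theta)\qquad\text{for some }O\in O(3)\text{ with }\det O=-1 .
\]
As $\gamma$ spans $\R^3$, we get $O^TJ=-J$ and $O^{2k}=I$. So $O$ is the reflection $x_3\mapsto-x_3$ composed with a rotation about $e_3$ by an angle $\pi l/k$, with $l\in\mathbb Z$. We have $l\not\equiv0$ modulo $2k$, since otherwise $\gamma$ would take the same value at consecutive zeros of $\kappa$.

\emph{Step 3: The number of folds.} Let $p_i$, $i\in\mathbb Z$, be the squared moduli of the Fourier coefficients of $\gamma$. Then
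\[
\sum p_i=1,\qquad\sum i^2p_i=\mu,\qquad\sum i^4p_i=\mu^2m .
\]
Modulo $2k$, the frequencies of $\gamma_1+\mathrm i\gamma_2$ are congruent to $l$ and those of $\gamma_3$ to $k$. In particular $p_0=0$. By \eqref{competitor} we have $\sum(i^2-1)(i^2-9)p_i<0$, so $p_2>0$. This excludes $k=1$, for which all frequencies are odd. Since $\mu<4$ we also have $p_1>0$, which for $k\ge2$ forces $l\equiv\pm1$. The horizontal frequencies are then odd, and $p_2>0$ gives $k=2$.
\end{proof}

\subsection{Rigidity}

We use two known results. The first is the rigidity estimate \cite[Theorem 3.1]{FJM02}. If $U\subset\R^3$ is a bounded Lipschitz domain and $y\in W^{1,2}(U;\R^3)$, then there is $Q\in SO(3)$ with
\begin{equation}\label{FJM}
\int_U|\nabla y-Q|^2\le C(U)\int_U\dist^2(\nabla y,SO(3)),
\end{equation}
and $C(U)$ is invariant under similarities. The second is Pakzad's developability theorem \cite{P}. The local form stated here is contained in \cite[Theorems 1 and 2]{LPS}.

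\begin{teo}[Developability]\label{thm:dev}
Let $U\subset\R^2$ be open. Let $F=\nabla'u$ for an isometric immersion $u\in W^{2,2}_{loc}(U;\R^3)$, or $F=\nabla'v$ for some $v\in W^{2,2}_{loc}(U)$ with $\det\nabla'^2v=0$. Then $F$ is continuous. For each $x\in U$, either $F$ is constant near $x$, or there is a line $\ell$ through $x$ such that $F$ is constant on the component of $\ell\cap U$ containing $x$.
\end{teo}

Let $y$ be a deformation of thickness $t$. We average $y$ and $\partial_zy$ in $z$, and convolve on $\Sigma$ with a radial mollifier of radius $t/4$. This gives smooth $\Theta$-periodic maps $u$ and $d$. The matrix field
\begin{equation}\label{R}
R:=(\nabla'u\,|\,d)
\end{equation}
is the corresponding average of $\nabla y$. The next lemma is the approximation argument of \cite{FJM02,FJM06}. Working on $\Sigma$ replaces the cuts made in \cite{SZ,GMS,KMP}.

\begin{lem}[Rigidity on the cover]\label{lem:rig}
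Let $D:=(a,b)\times(-L,L)$ with $a>0$ and $L\ge5\pi$, and let $t\le\min\{a,1\}$. Let $y$ be a deformation of thickness $t$ on $(a-t/2,b+t/2)$, and put $\E:=\E_{\alpha,t}(y)$. Then, with $C=C(D,W,\bar\alpha)$,
\begin{gather}
\frac1t\int_{D\times(-t/2,t/2)}|\nabla y-R|^2+t^2\int_D|\nabla'R|^2+\int_D\dist^2(R,SO(3))\le C\E,\label{rig1}\\
\|R^TR-I\|_{L^1(D)}\le C(\E^{1/2}+\E),\qquad\min_{Q\in SO(3)}\|R-Q\|^2_{W^{1,2}(D)}\le C\frac{\E}{t^2}.\label{rig2}
\end{gather}
\end{lem}

\begin{proof}
For $x\in D$ the disc $B_{t/2}(x)\subset\Sigma$ is Euclidean. Let $Q_x$ be given by \eqref{FJM} on the cylinder $Z_x:=B_{t/2}(x)\times(-t/2,t/2)$. Since $R-Q_x$ is an average of $\nabla y-Q_x$, on $B_{t/4}(x)$ we have
\[
|R-Q_x|^2+t^2|\nabla'R|^2\le\frac C{t^3}\int_{Z_x}\dist^2(\nabla y,SO(3)).
\]
So the left-hand side of \eqref{rig1}, with $B_{t/4}(x)$ in place of $D$, is at most $\frac Ct\int_{Z_x}\dist^2(\nabla y,SO(3))$. Cover $D$ by such discs in such a way that the cylinders have bounded overlap. The cylinders meet a bounded number of periods, and $\dist(\nabla y,SO(3))$ is $\Theta$-periodic. Summing gives \eqref{rig1}.

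The first bound in \eqref{rig2} follows from $|R^TR-I|\le C(s+s^2)$, where $s=\dist(R,SO(3))$. The second follows from Poincar\'e's inequality, with $Q$ a rotation closest to the mean of $R$.
\end{proof}

The defect is detected by a linear functional of the strain. Fix $\chi\in C_c^\infty(1/2,3/4)$ with $\int\chi=1$. For a field $S$ of symmetric $2\times2$ matrices, with polar components $S_{rr}$ and $S_{\theta\theta}$, set
\[
\mathcal L_\Theta(S):=\int_0^\Theta\int_0^\infty\big(\chi S_{rr}+r\chi'S_{\theta\theta}\big)\,dr\,d\theta .
\]
Since $\int r\chi'=-1$, this functional vanishes on constant multiples of the identity.

\begin{lem}\label{lem:hol}
Let $R$ be as in \eqref{R} on $D_0:=(1/2,3/4)\times(-5\pi,5\pi)$, and let $S:=\sym(R-I)''$. Then, with $C=C(\bar\alpha)$,
\[
|\alpha|\le C\|R-I\|_{W^{1,2}(D_0)},\qquad|\mathcal L_\Theta(S)+\sin\alpha|\le C|\alpha|\,\|R-I\|_{W^{1,2}(D_0)} .
\]
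\end{lem}

\begin{proof}
The map $\partial_ru=Re_r$ is $\Theta$-periodic, so $R(r,\Theta)e_r(\Theta)=R(r,0)e_1$. By the trace inequality,
\[
2|\sin(\alpha/2)|=|e_r(\Theta)-e_1|\le C\|R-I\|_{W^{1,2}(D_0)} .
\]
This is the first bound, because $|\alpha|\le\bar\alpha<2\pi$. Next we have
\[
1+S_{rr}=\partial_r(u\cdot e_r),\qquad r(1+S_{\theta\theta})=\partial_\theta(u\cdot e_\theta)+u\cdot e_r .
\]
After an integration by parts in $r$, the terms containing $u\cdot e_r$ cancel in $\mathcal L_\Theta(S)$. By the periodicity of $u$ we are left with
\[
\mathcal L_\Theta(S)=\int\chi'\,u(r,0)\cdot\big(e_\theta(\Theta)-e_\theta(0)\big)dr=-\int\chi\,R(r,0)e_1\cdot(\sin\alpha,\cos\alpha-1,0)\,dr .
\]
The trace inequality gives the second bound.
\end{proof}

We now introduce the weight used in the penalisation,
\[
w(r):=\min\{r,1/r\}.
\]
It is summable over dyadic scales, namely
\begin{equation}\label{sumw}
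\sum_{k\in\mathbb Z}w(2^kr)\le4\qquad\text{for all }r>0,
\end{equation}
but $w(|x|)$ is not integrable along any straight line. The latter fact gives the following result. Its first step is a version of the classical cylinder argument of Hartman and Nirenberg \cite{HN}.

\begin{lem}[Rigidity of cones]\label{lem:liouville}
Let $F$ be defined on all of $\Sigma$ and be of one of the two types in Theorem \ref{thm:dev}. Assume that
\begin{equation}\label{weighted}
\int_{\{|\theta|<L\}}w\,|\nabla'F|^2dx<\infty\qquad\text{for every }L>0 .
\end{equation}
Then $F$ does not depend on $r$.
\end{lem}

\begin{proof}
\emph{Step 1: Half-planes.} Let $H=\{|\theta-\theta_1|<\pi/2\}$, which is isometric to a half-plane. Suppose that $F$ equals a constant $F_0$ on a complete line $\ell\subset H$. We claim that $F$ is constant on $H$.

Let $\ell'\subset H$ be a line parallel to $\ell$ on which $F$ takes a value $F_1\neq F_0$. The set $\{x\in\ell':F(x)=F_1\}$ is closed. Apply Theorem \ref{thm:dev} in $H$ at one of its points. A line through this point on which $F=F_1$ in $H$ cannot meet $\ell$, so it must be $\ell'$. In both alternatives of the theorem the point is interior to the set, relative to $\ell'$. Hence the set is all of $\ell'$.

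Thus $F$ is constant on every line in $H$ parallel to $\ell$, and $\nabla'F$ depends only on the transversal coordinate. Since $w$ has infinite integral on each of these lines, \eqref{weighted} and Fubini's theorem give $\nabla'F=0$ in $H$.

\emph{Step 2: Conclusion.} Let $x_0=(r_0,\theta_0)$ be a point near which $F$ is not constant. The set $U:=\{|\theta-\theta_0|<\pi\}$ is isometric to the plane slit along the ray opposite to $x_0$. Let $\ell$ be the line through $x_0$ given by Theorem \ref{thm:dev} in $U$. Suppose that $\ell$ misses the origin. The parallel line through the origin then bounds an open half-plane which contains $\ell$ and does not meet the slit. By Step 1, $F$ is constant near $x_0$, a contradiction. Hence $F$ is constant on the ray $\{\theta=\theta_0\}$.

Along a ray which contains no such point $x_0$, the map $F$ is locally constant, and therefore constant as well.
\end{proof}

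\subsection{Penalised Three-dimensional Cell Problem}\label{sec:aux}

For $\lambda>0$, $t>0$ and $M\ge2$ we define
\[
\Psi_\lambda(\alpha,t,M):=\frac1{|\alpha|t^2\log2}\ \inf_y\ \E_{\alpha,t}\big(y;\mathbf 1_{(1,2)}+\lambda w\big),
\]
where $y$ ranges over the deformations of thickness $t$ on $(1/M,M)$. As in \cite{GMS}, the parameter $\lambda$ is kept fixed while passing to the limit and is sent to zero at the very end. The next proposition describes the sequences on which the penalisation is bounded.

\begin{prop}\label{prop:cell}
Let $\alpha_j\to\alpha_0\in\A$, $t_j/\delta_j\to0$ and $M_j\to\infty$. Let $y_j$ be deformations of thickness $t_j$ on $(1/M_j,M_j)$, with angle $\alpha_j$, such that
\begin{equation}\label{penal}
\E_{\alpha_j,t_j}(y_j;w)\le K\delta_j^2t_j^2 .
\end{equation}
Then, along a subsequence,
\begin{equation}\label{cellbound}
\liminf_{j\to\infty}\frac{\E_{\alpha_j,t_j}(y_j;\mathbf 1_{(1,2)})}{\delta_j^2t_j^2\log2}\ge\psi(\alpha_0).
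\end{equation}
If $\alpha_0\ne0^\pm$, there is $\gamma\in\K_{\alpha_0}$ such that \eqref{cellbound} holds with $\F_{\alpha_0}(\gamma)/|\alpha_0|$ on the right, and $\nabla y_j(x,t_j\zeta)\to R_\gamma$ in $L^2(D\times(-1/2,1/2))$ for every $D\subset\subset\Sigma$.
\end{prop}

\begin{proof}
We regard $\nabla y_j$ as a function of $x$ and $\zeta=z/t_j\in(-1/2,1/2)$. All bounds and limits below hold on every rectangle $D\subset\subset\Sigma$ for large $j$, with constants depending on $D$. We pass to diagonal subsequences without relabelling. Note that $t_j\to0$.

\emph{Step 1: Linearisation of the energy.} This step follows \cite{FJM02}. Let $u_j,d_j,R_j$ be as in \eqref{R}, and let $\Pi_j(x)$ be a measurable choice of a rotation closest to $R_j(x)$. By \eqref{penal} and \eqref{rig1},
\begin{equation}\label{bounds}
\|\nabla y_j-R_j\|_{L^2}+\|R_j-\Pi_j\|_{L^2}\le C\delta_jt_j,\qquad\|\nabla'R_j\|_{L^2}\le C\delta_j .
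\end{equation}
Hence $R_j$ converges weakly in $W^{1,2}$ to a field $R$ with values in $SO(3)$. The fields $R_j$, $\Pi_j$ and $\nabla y_j$ all converge to $R$ strongly in $L^2$. Moreover, weakly in $L^2$,
\[
\frac{\partial_id_j}{\delta_j}\rightharpoonup b_i\quad(i=1,2),\qquad H_j:=\frac{\nabla y_j-\Pi_j}{\delta_jt_j}\rightharpoonup H,\qquad G_j:=\Pi_j^TH_j\rightharpoonup G:=R^TH .
\]
For $i=1,2$ we have, in the sense of distributions,
\[
\partial_\zeta(H_je_i)=\frac{\partial_i\partial_zy_j}{\delta_j}=\frac{\partial_id_j}{\delta_j}+\partial_i\Big(\frac{\partial_zy_j-d_j}{\delta_j}\Big)\to b_i ,
\]
because the last bracket is $O(t_j)$ in $L^2$. Therefore
\[
G''(x,\zeta)=G_0(x)+\zeta A(x),\qquad A_{ki}:=Re_k\cdot b_i .
\]

By frame indifference $W(\nabla y_j)=W(I+\delta_jt_jG_j)$. Let $\chi_j$ be the characteristic function of $\{|G_j|\le(\delta_jt_j)^{-1/2}\}$. Then $\chi_j\to1$ in measure, so $\chi_jG_j\rightharpoonup G$. Taylor's formula gives, with an error $o(1)$ which is uniform in space,
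\[
(\delta_jt_j)^{-2}W(\nabla y_j)\ge\tfrac12Q_3(\chi_jG_j)-o(1)|G_j|^2 .
\]
We also have $\int_{-1/2}^{1/2}Q_3(G)\,d\zeta\ge\frac1{12}Q_2(A)$. We apply weak lower semicontinuity on compact subsets of $\{0<\theta<\Theta_0\}$ and exhaust this set. For $\varphi=\mathbf 1_{(1,2)}$ and for $\varphi=w$ we obtain
\begin{equation}\label{lsc}
\liminf_{j\to\infty}\frac{\E_{\alpha_j,t_j}(y_j;\varphi)}{\delta_j^2t_j^2}\ge\frac1{24}\int_{\{0<\theta<\Theta_0\}}\varphi\,Q_2(A)\,dx .
\end{equation}
In particular $w|\sym A|^2$ is integrable on $\{0<\theta<\Theta_0\}$.

\emph{Step 2: The case $\alpha_0\ne0^\pm$.} Up to additive constants, $u_j$ converges weakly in $W^{2,2}$ and locally uniformly to a $\Theta_0$-periodic map $u$. Since $R\in SO(3)$, the map $u$ is an isometric immersion and $R=(\nabla'u\,|\,n)$, where $n$ is its unit normal. Then $b_i=\partial_in/\delta_0$, the matrix $A$ is symmetric, and $\partial_i\partial_ku=-\delta_0A_{ki}\,n$. The function $|\nabla'^2u|$ is $\Theta_0$-periodic, so $F=\nabla'u$ satisfies \eqref{weighted}.

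By Lemma \ref{lem:liouville}, both $\partial_ru$ and $\frac1r\partial_\theta u$ are independent of $r$. Hence $u=r\gamma(\theta)$ up to a constant. It follows that $\gamma\in\K_{\alpha_0}$, $R=R_\gamma$ and
\[
A=-\frac{\kappa}{\delta_0r}\,(e_\theta\otimes e_\theta)'' .
\]
For $\varphi=\mathbf 1_{(1,2)}$ the right-hand side of \eqref{lsc} equals $\F_{\alpha_0}(\gamma)\log2/|\alpha_0|$, as required.

\emph{Step 3: The case $\alpha_0=0^\pm$.} Now $\delta_j\to0$ and $\Theta_0=2\pi$. By \eqref{rig2} we may compose $y_j$ with a rotation so that
\[
P_j:=\frac{R_j-I}{\delta_j}
\]
is bounded in $W^{1,2}(D_0)$. We assume this was done before Step 1. By \eqref{bounds}, $P_j$ is then bounded in $W^{1,2}$ on every rectangle. So $R=I$, and $P_j\to P$ weakly in $W^{1,2}$ and strongly in $L^2$. From \eqref{rig2} and $t_j/\delta_j\to0$ we get
\begin{equation}\label{metric}
\frac2{\delta_j}\sym P_j+P_j^TP_j=\frac{R_j^TR_j-I}{\delta_j^2}\to0\qquad\text{in }L^1 .
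\end{equation}
In particular $P$ is skew-symmetric. The rows $(0,P_{12})$ and $(-P_{12},0)$ of $P''$ are limits of gradients, so $P_{12}$ is constant. Up to additive constants, $u_j\cdot e_3/\delta_j$ converges weakly in $W^{2,2}$ to a $2\pi$-periodic function $v$, and $P_{3i}=-P_{i3}=\partial_iv$. Since $b_i=\partial_iPe_3$, we find $A=-\nabla'^2v$.

Let $S_j:=\sym(R_j-I)''$. By \eqref{metric},
\begin{equation}\label{strain}
\frac{S_j}{\delta_j^2}\to-\frac12\big(P_{12}^2\,I''+\nabla'v\otimes\nabla'v\big)\qquad\text{in }L^1 .
\end{equation}
Each $S_j$ is a symmetrised gradient, so $\curl\curl S_j=0$. In the limit this gives
\[
\det\nabla'^2v=-\tfrac12\curl\curl(\nabla'v\otimes\nabla'v)=0 .
\]
As in Step 2, Lemma \ref{lem:liouville} applies to $F=\nabla'v$. Hence $v=rf(\theta)$ up to a constant, with $f\in W^{2,2}_{loc}(\R)$ periodic, and
\[
A=-\frac{f''+f}{r}\,(e_\theta\otimes e_\theta)'' .
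\]

It remains to check the constraint in \eqref{lincell}. Lemma \ref{lem:hol} gives $\mathcal L_{\Theta_j}(S_j)/\delta_j^2\to\mp1$. By \eqref{strain} the same quantity converges to
\[
-\frac12\int_0^{2\pi}\int_0^\infty\big(\chi f^2+r\chi'f'^2\big)\,dr\,d\theta=-\frac12\int_0^{2\pi}(f^2-f'^2)\,d\theta .
\]
Thus $f$ is admissible for $\psi(0^\pm)$, and \eqref{lsc} yields \eqref{cellbound}.
\end{proof}

\begin{cor}\label{cor:cell}
If $\alpha_j\to\alpha_0\in\A$, $t_j/\delta_j\to0$ and $M_j\to\infty$, then for every $\lambda>0$
\[
\liminf_{j\to\infty}\Psi_\lambda(\alpha_j,t_j,M_j)\ge\psi(\alpha_0).
\]
\end{cor}

\begin{proof}
We may assume that the lower limit is a finite limit. Almost minimisers then satisfy \eqref{penal}, with $K$ depending on $\lambda$. We apply Proposition \ref{prop:cell} and drop the penalisation, which is nonnegative.
\end{proof}

\section{A uniform estimate of the energy}

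The previous section concerns large values of $|\alpha|/h^2$. The following bounds cover the remaining range.

\begin{prop}\label{prop:unif}
There is $C=C(W,\bar\alpha)$ such that, for $0<|\alpha|\le\bar\alpha$ and $0<h\le1/2$,
\[
\frac1C\min\{\alpha^2,|\alpha|h^2\}\le E(\alpha,h)\le C\alpha^2 .
\]
\end{prop}

\begin{proof}
The flat deformation $y=r\,e_r(2\pi\theta/\Theta)+ze_3$ has $\dist(\nabla y,SO(3))=|\alpha|/\Theta$. This proves the upper bound.

Let $y$ be any deformation on $(0,1)$, with energy $\E$. We apply Lemma \ref{lem:rig} on $D_0$ and rotate $y$ so that $\|R-I\|^2_{W^{1,2}(D_0)}\le C\E/h^2$. The identity
\[
2\sym(R-I)=(R^TR-I)-(R-I)^T(R-I)
\]
and \eqref{rig2} give $|\mathcal L_\Theta(S)|\le C(\E^{1/2}+\E/h^2)$. The first bound of Lemma \ref{lem:hol} gives $|\alpha|\le C\E^{1/2}/h$. Using also the second bound, we obtain
\[
|\alpha|\le|\sin\alpha|+C\alpha^2\le|\mathcal L_\Theta(S)|+C\frac{\E}{h^2}\le C\Big(\E^{1/2}+\frac{\E}{h^2}\Big).
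\]
One of the last two terms is therefore at least $|\alpha|/2C$, which is the lower bound.
\end{proof}

\section{Proof of the main results}

In the next two propositions we fix sequences with
\begin{equation}\label{regime}
\alpha_j\to\alpha_0\in\A,\qquad T_j:=\log\frac{\delta_j}{h_j}\to\infty .
\end{equation}
We put $N_j:=\lfloor T_j/\log2\rfloor$ and $m_j:=\lceil\sqrt{N_j}\,\rceil$. We consider the set of scales
\[
J_j:=\{k\in\mathbb N:\ m_j\le k\le N_j-m_j\},
\]
which satisfies $\#J_j/N_j\to1$. Given a deformation $y$ of thickness $h_j$ on $(0,1)$ and $k\in J_j$, let
\[
y^k(r,\theta,z):=2^ky(2^{-k}r,\theta,2^{-k}z).
\]
We regard $y^k$ as a deformation of thickness $t_{j,k}:=2^kh_j$ on $(2^{-m_j},2^{m_j})$. Then $t_{j,k}/\delta_j\le2^{-m_j}$, and a change of variables gives
\begin{equation}\label{scaling}
t_{j,k}^{-2}\,\E_{\alpha_j,t_{j,k}}(y^k;\varphi)\le h_j^{-2}\,\E_{\alpha_j,h_j}\big(y;\varphi(2^k\cdot)\big).
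\end{equation}

\begin{prop}[Lower Bound]\label{prop:lower}
Under \eqref{regime},
\[
\liminf_{j\to\infty}\frac{E(\alpha_j,h_j)}{\delta_j^2h_j^2T_j}\ge\psi(\alpha_0).
\]
\end{prop}

\begin{proof}
Fix $\lambda>0$ and take $\varphi=\mathbf 1_{(1,2)}+\lambda w$. By \eqref{sumw} we have $\sum_k\varphi(2^kr)\le1+4\lambda$. We sum \eqref{scaling} over $k\in J_j$ and take the infimum over $y$. This gives
\[
(1+4\lambda)\frac{E(\alpha_j,h_j)}{\delta_j^2h_j^2}\ge\#J_j\,\log2\ \min_{k\in J_j}\Psi_\lambda(\alpha_j,t_{j,k},2^{m_j}).
\]
Corollary \ref{cor:cell} applies along the minimising indices, and $\#J_j\log2/T_j\to1$. We let $j\to\infty$ and then $\lambda\to0$.
\end{proof}

For the upper bound we use the customary cone with a flattened core, as in \cite{SN,O17}, thickened as in \cite{FJM02}. To be uniform in $\alpha$, the strain in the core must be of order $\delta^2$.

\begin{prop}[Upper Bound]\label{prop:upper}
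Under \eqref{regime},
\[
\limsup_{j\to\infty}\frac{E(\alpha_j,h_j)}{\delta_j^2h_j^2T_j}\le\psi(\alpha_0).
\]
\end{prop}

\begin{proof}
Fix $\eps>0$, the curves $\gamma_j$ of Lemma \ref{lem:curves}, and $\vartheta\in C_c^\infty((0,\Theta_0);[0,1])$. We take $j$ large and omit it from the notation. Constants may depend on $\Lambda$ and $\vartheta$.

\emph{Step 1: Construction.} After a rotation $n(0)=e_3$. Since $|n'|\le\Lambda\delta$, and $\gamma,\gamma'$ are orthogonal to $n$, we have
\begin{equation}\label{small}
|n-e_3|+|\gamma_3|+|\gamma_3'|\le C\delta,\qquad1-n_3=\tfrac12|n-e_3|^2\le C\delta^2 .
\end{equation}
Let $\rho:=h/\delta$, so that $T=\log(1/\rho)$. Choose a smooth $\eta(r)\in[0,1]$ with $\eta=0$ for $r\le\rho/2$, $\eta=1$ for $r\ge\rho$, and $\rho|\eta'|+\rho^2|\eta''|\le C$. Let $g$ be the $\Theta$-periodic extension of $\vartheta\kappa R_\gamma\xi$ from $(0,\Theta)$, with $\xi$ as in \eqref{xi}. Then $\|g\|_{C^1}\le C\delta$. Writing $\bar\gamma:=\gamma-\gamma_3e_3$, we define
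\[
u:=r\bar\gamma+r\eta\gamma_3e_3,\qquad d:=e_3+\eta(n-e_3)-r\eta'\gamma_3\bar\gamma,\qquad y:=u+zd-\frac{z^2\eta}{2r}\,g .
\]

\emph{Step 2: The core $r<\rho$.} We have
\[
\partial_ru=\bar\gamma+(\eta+r\eta')\gamma_3e_3,\qquad\tfrac1r\partial_\theta u=\bar\gamma'+\eta\gamma_3'e_3 .
\]
Recall \eqref{small}, and note that $n\cdot\bar\gamma=-n_3\gamma_3$ and $n\cdot\bar\gamma'=-n_3\gamma_3'$. The terms of order $\delta$ in $d\cdot\partial_ru$ and $d\cdot\frac1r\partial_\theta u$ then cancel. It follows that $F:=(\nabla'u\,|\,d)$ satisfies
\[
|F^TF-I|\le C\delta^2,\qquad|F-R_\gamma|\le C\delta .
\]
Hence $\dist(F,SO(3))\le C\delta^2$. Indeed $\det F>0$ if $\delta$ is small, and otherwise the second bound suffices. Moreover
\[
|\nabla y-F|\le C\delta\Big(\frac h\rho+\frac{h^2}{\rho^2}\Big)\le C\delta^2 .
\]
The energy of the core is thus at most $C\delta^4\rho^2=C\delta^2h^2$.

\emph{Step 3: The region $\rho<r<1$.} Here $u=r\gamma$ and $d=n$. With $Z:=e_\theta\otimes e_\theta+\vartheta\xi\otimes e_3$ we have, for $0<\theta<\Theta$,
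\[
R_\gamma^T\nabla y=I-\frac{z\kappa}{r}\,Z+O\Big(\frac{z^2\delta}{r^2}\Big).
\]
Since $|z|/r\le C\rho/r$, Taylor's formula and assumption (iii) give
\[
W(\nabla y)\le\frac{z^2}{2r^2}\Big(\kappa^2Q_3(Z)+\delta^2\omega(\rho/r)\Big),
\]
where $\omega$ is bounded, independent of $j$, and tends to zero at zero. We have $\int_\rho^1\omega(\rho/r)\,dr/r=o(T)$. Integrating and adding the core, we obtain
\[
\frac{\E_{\alpha,h}(y)}{\delta^2h^2T}\le\frac1{24\delta^2}\int_0^\Theta\kappa^2Q_3(Z)\,d\theta+o(1).
\]
By \eqref{xi}, $Q_3(Z)=q$ where $\vartheta=1$. So the upper limit is at most
\[
\psi(\alpha_0)+\eps+C(W)\Lambda^2\,\big|\{\theta\in(0,\Theta_0):\vartheta(\theta)\ne1\}\big| .
\]
We make the last term small by the choice of $\vartheta$, and then let $\eps\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:comp}]
We use the notation above with $\alpha_j=\alpha$, so that $N_j\log2=|\log h_j|+O(1)$. For $k\in J_j$ set
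\[
a_{j,k}:=\frac{\E_{\alpha,t_{j,k}}(y_j^k;\mathbf 1_{(1,2)})}{t_{j,k}^2\log2},\qquad p_{j,k}:=\frac{\E_{\alpha,t_{j,k}}(y_j^k;w)}{t_{j,k}^2}.
\]
By \eqref{scaling} and \eqref{sumw},
\begin{equation}\label{sums}
\sum_ka_{j,k}\le\frac{\E_{\alpha,h_j}(y_j)}{h_j^2\log2},\qquad\sum_kp_{j,k}\le CN_j .
\end{equation}
For $K\in\mathbb N$ let $I_j^K:=\{k\in J_j:p_{j,k}\le K\}$. Then $\#(J_j\setminus I_j^K)\le CN_j/K$.

We claim that there is $j(K)$ such that, for $j\ge j(K)$ and $k\in I_j^K$, some $\gamma\in\K_\alpha$ satisfies
\begin{equation}\label{good}
D_k(y_j,\gamma)\le1/K,\qquad\F_\alpha(\gamma)\le a_{j,k}+1/K .
\end{equation}
If not, there are infinitely many $j$ and indices $k_j\in I_j^K$ for which no such curve exists. Proposition \ref{prop:cell}, applied to $y_j^{k_j}$, then produces a curve satisfying \eqref{good} along a subsequence. This is a contradiction.

Choose $K_j\to\infty$ so slowly that $j\ge j(K_j)$ for large $j$, and put $I_j:=I_j^{K_j}$. The conclusion follows from \eqref{sums} and \eqref{good}.
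\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Denote by $\phi(\alpha,h)$ the quotient in (i). Propositions \ref{prop:lower} and \ref{prop:upper} show that
\begin{equation}\label{seq}
\phi(\alpha_j,h_j)\to\psi(\alpha_0)\qquad\text{whenever \eqref{regime} holds.}
\end{equation}
In particular $\phi(\alpha,h)\to\psi(\alpha)$ as $h\to0$ for each fixed $\alpha$. Given $\alpha_j\to\alpha_0$, we can therefore choose $h_j\le\delta_j/j$ with $|\phi(\alpha_j,h_j)-\psi(\alpha_j)|\le1/j$. Then \eqref{seq} gives $\psi(\alpha_j)\to\psi(\alpha_0)$. So $\psi$ is continuous, and it is positive by Remark \ref{rem:pos}.

If (i) failed, it would fail along a sequence satisfying \eqref{regime}, because $\A$ is compact. This contradicts \eqref{seq} and the continuity of $\psi$.

For (ii), part (i) and Theorem \ref{thm:comp} give
\[
\frac1{N_j}\sum_{k\in I_j}\big(\F_\alpha(\gamma_{j,k})-\min\F_\alpha\big)\to0 .
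\]
The summands are nonnegative. After removing $o(N_j)$ indices from $I_j$, they tend to zero uniformly. By Remark \ref{rem:pos}, the $C^1$ distance of $\gamma_{j,k}$ from the set of minimisers then tends to zero uniformly in $k$. Since $R_\gamma$ depends continuously on $\gamma\in C^1$, we may replace each $\gamma_{j,k}$ by a closest minimiser.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:law}]
Put $X:=|\alpha|/h^2$. The function $\psi$ is bounded above and below by positive constants. By Theorem \ref{thm:sharp} there is $X_0\ge2$ such that $E(\alpha,h)$ is comparable to $|\alpha|h^2\log X$ for $X\ge X_0$. For $X\le X_0$, Proposition \ref{prop:unif} shows that $E(\alpha,h)$ is comparable to $\alpha^2=|\alpha|h^2X$. In both ranges this is comparable to $|\alpha|h^2\log(1+X)$.
\end{proof}

\end{document}
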